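\documentclass[10pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage{hyperref}

\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mor}{Mor}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Dims}{\mathcal{D}}
\newcommand{\Inds}{\mathcal{I}}
\newcommand{\Xs}{\mathcal{X}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\CatC}{\mathcal{C}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Rem}[Theorem]{Remark}
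\newtheorem{Exa}[Theorem]{Example}
\newtheorem{Not}[Theorem]{Notation}

\numberwithin{equation}{section}

\begin{document}

\title{The indices of finite depth subfactors are well ordered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Haagerup, the indices of finite depth subfactors have a gap just above $4$. We show that they have a gap just above every real number, and that the same holds for the Frobenius--Perron dimensions of objects in fusion categories. Both sets are well ordered of order type $\omega^{\omega}$. We prove that the first three accumulation points of the set of dimensions are $2$, $2\sqrt{2}$ and $3$, and that the first accumulation point of accumulation points is $4$. As applications, we consider principal graphs with bounded branching and limits of finite depth planar algebras.
\end{abstract}

\maketitle

\tableofcontents

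\section*{Introduction}

The \emph{index} of a subfactor was defined by V.F.R. Jones in \cite{Jon1}, where its values below $4$ were found to be the numbers $4\cos^2(\pi/q)$. Above $4$ all values occur, but for subfactors of \emph{finite depth} the quantization persists. Haagerup showed that their indices avoid the interval $(4,\frac{5+\sqrt{13}}{2})$ \cite{Haa}, and the classification has since been carried up to index $5\frac14$ \cite{JMS,AMP}. Such an index is a particular instance of the \emph{Frobenius--Perron dimension} of an object in a fusion category. For these dimensions, Calegari, Morrison and Snyder proved that exactly five values occur in the interval $(2,\frac{76}{33})$ \cite{CMS}.

In the standard examples, which are built from quantum groups at roots of unity, dimensions approach their limits from below. The problem list \cite{AIM} asks whether this is a general phenomenon: can the dimensions of objects in fusion categories, or the indices of finite depth subfactors, accumulate \emph{from above}? Neither graph theory nor hyperfiniteness excludes this. The squared norms of finite graphs are dense in $[2+\sqrt5,\infty)$ \cite{She}, and every number in $[16,\infty)$ is the index of an irreducible hyperfinite subfactor \cite{WW}.

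Our main theorem answers the question in the negative. Both sets are \emph{well ordered}, and their order type is $\omega^\omega$, as for the volumes of hyperbolic $3$-manifolds \cite{Thu}. In particular, Haagerup's gap has a counterpart above every real number $\lambda$, and for algebraic $\lambda$ such a gap can be computed. We also locate the first accumulation points of the set of dimensions. They are $2$, $2\sqrt2$ and $3$, so that the five numbers of \cite{CMS} begin a sequence which increases to $2\sqrt{2}$ and exhausts the dimensions in $(2,2\sqrt2)$. The dimensions below $4$ have order type exactly $\omega^2$.

The restriction on fusion categories which we use is the theorem of Etingof, Nikshych and Ostrik that dimensions are cyclotomic integers \cite{ENO}. The arithmetic tools are classical: the bound of Cassels and Loxton on the number of roots of unity needed to write a cyclotomic integer \cite{Cas,Lox}, the equidistribution of Galois orbits of torsion points (the elementary case of \cite{Bil}), and coefficient inequalities of the type found in \cite{CV}. The idea of combining Loxton's bound with the geometry of torsion points in tori is that of Dvornicich and Zannier \cite{DZ}. For closely related work we mention \cite{CMS,CG}, as well as \cite{MOS}, which studies the limit points of the mean squares of cyclotomic integers.

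We give two applications. First, principal graphs with a bounded amount of branching give only finitely many indices above $4$. For graphs obtained by growing legs on a fixed graph this is known from \cite{AY,CMS,CG}. Secondly, a limit of finite depth planar algebras has algebraic index, and if the limit has property (T), then the index is eventually constant along the sequence. We do not decide whether the two sets are closed, nor do we find the first accumulation point above $4$ of the set of indices.

The paper is organized in five sections.

The first two are preparatory. In the \emph{first section}, we introduce the sets to be studied, and recall how their elements can be written as short sums of roots of unity. In the \emph{second section}, we place the Galois orbits of such sums in a compact space, and attach to each point of this space a \emph{house} and a \emph{rank}.

The next two sections contain the main results. In the \emph{third section} we prove the well-ordering theorem together with its effective form. In the \emph{fourth section} we determine the first accumulation points.

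The \emph{fifth section} treats the applications to subfactors.

\emph{Note}: fusion categories are over $\C$, and are not assumed to be unitary, pivotal or braided. We write $\T$ for the unit circle, $\zeta_N=e^{2\pi i/N}$, and $\mu$ and $\varphi$ for the functions of M\"obius and Euler.

\section{Dimensions and cyclotomic integers}

We begin by translating the problem into one about sums of roots of unity. Nothing in this section is new.

\subsection{Dimensions and indices}

Recall that the Frobenius--Perron dimension $\FP(X)$ of an object $X$ in a fusion category is the spectral radius of the matrix of multiplication by $X$ on the Grothendieck ring. This matrix has non-negative integer entries, so $\FP(X)$ is one of its eigenvalues.

\begin{Def}
We denote by
\begin{itemize}
\item[$\bullet$] $\Dims$ the set of all $\FP(X)$, with $X$ a non-zero object in a fusion category,
\item[$\bullet$] $\Inds$ the set of all indices $[M:N]$ of finite depth inclusions of II$_1$ factors,
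\item[$\bullet$] $\Inds_0$ the set of indices of those finite depth inclusions which are irreducible and hyperfinite.
\end{itemize}
\end{Def}

If $N\subseteq M$ has finite depth, the $N$-bimodule $L^2(M)$ generates a fusion category, in which it has Frobenius--Perron dimension $[M:N]$. Hence
\[\Inds_0\subseteq \Inds\subseteq \Dims\subseteq [1,\infty).\]

\begin{Exa}\label{ExaBasic}
\begin{enumerate}[label=(\arabic*)]
\item The Temperley--Lieb--Jones fusion categories contain simple objects of dimension $2\cos(\pi/q)$ for $q\geq 3$, and of dimension $1+2\cos(2\pi/q)$ for $q\geq 4$. The Jones subfactors give $4\cos^2(\pi/q)\in \Inds_0$ for $q\geq 3$.
\item Taking Deligne products of categories and tensor products of subfactors, we see that $\Dims$ and $\Inds_0$ are closed under multiplication.
\end{enumerate}
\end{Exa}

\begin{Not}
For an algebraic integer $\alpha$, we write $\Conj(\alpha)\subseteq \C$ for its set of Galois conjugates. The \emph{house} $h(\alpha)$ is the maximum of $|\beta|$ over $\beta\in \Conj(\alpha)$, and $\mathcal{M}(\alpha)$ is the mean of $|\beta|^2$ over the same set. A \emph{cyclotomic integer} is an element of some ring $\Z[\zeta_N]$.
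\end{Not}

\begin{Rem}\label{RemMean}
If $\alpha\neq 0$, the product of its conjugates is a non-zero integer. By the inequality between arithmetic and geometric means, the mean of $|\beta|$ over $\Conj(\alpha)$ is then at least $1$, and likewise $\mathcal{M}(\alpha)\geq 1$.
\end{Rem}

\begin{Theorem}[{\cite[Corollary 8.54]{ENO}}]\label{TheoENO}
Every element of $\Dims$ is a cyclotomic integer.
\end{Theorem}

As cyclotomic fields have abelian Galois group, all conjugates of an element $\alpha\in \Dims$ are real. They are eigenvalues of the integer matrix whose spectral radius is $\alpha$. Thus
\begin{equation}\label{EqHouse}
\Conj(\alpha)\subseteq [-\alpha,\alpha],\qquad h(\alpha)=\alpha,\qquad \alpha\in \Dims.
\end{equation}

\subsection{Sums of roots of unity}

The following is a weak form of Loxton's theorem \cite{Lox}. As we want the bound to be computable, we include a proof, which rests on two identities of Cassels \cite{Cas}.

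\begin{Prop}\label{PropLox}
For each $B\in \frac12\N$ one can compute a number $n(B)$ such that every cyclotomic integer $\alpha$ with $\mathcal{M}(\alpha)\leq B$ is a sum of at most $n(B)$ roots of unity.
\end{Prop}

\begin{proof}
We use induction on $B$. For $B<1$ we have $\alpha=0$. Let then $B\geq 1$ and $\alpha\neq 0$. Multiplying $\alpha$ by a root of unity, we may assume that $\alpha\in \Z[\zeta_N]$ with $N$ as small as possible.

Assume first that $p^2$ divides $N$ for some prime $p$. Write $\alpha=\sum_{j=0}^{p-1}\alpha_j\zeta_N^j$ with $\alpha_j\in \Z[\zeta_{N/p}]$. The automorphisms over $\Q(\zeta_{N/p})$ multiply $\zeta_N$ by the $p$-th roots of unity, and averaging over them gives
\[\mathcal{M}(\alpha)=\sum_j \mathcal{M}(\alpha_j).\]
At most $B$ of the $\alpha_j$ are non-zero by Remark \ref{RemMean}, and at least two are non-zero by minimality of $N$. So $\mathcal{M}(\alpha_j)\leq B-1$ for all $j$, and $\alpha$ is a sum of at most $B\,n(B-1)$ roots of unity.

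Assume next that $N$ is squarefree and has a prime divisor $p\geq 4B^2$. Write $\alpha=\sum_{j=0}^{p-1}\alpha_j\zeta_p^j$ with $\alpha_j\in \Z[\zeta_{N/p}]$. Now averaging gives
\begin{equation}\label{EqCas}
(p-1)\mathcal{M}(\alpha)=\sum_{i<j}\mathcal{M}(\alpha_i-\alpha_j).
\end{equation}
We may subtract one and the same element from all $\alpha_j$, and so arrange that $0$ is a most frequent value among them. Let $l$ be the number of non-zero $\alpha_j$. Again $l\geq 2$ by minimality of $N$. Each $\alpha_i$ differs from at least $l$ of the others, so the right hand side of \eqref{EqCas} is at least $pl/2$, and $l\leq 2B$. Keeping in \eqref{EqCas} only the pairs with exactly one zero entry, we get
\[\sum_j\mathcal{M}(\alpha_j)\leq \frac{(p-1)B}{p-2B}\leq B+\frac12,\]
where the last inequality is equivalent to $p\geq 4B^2$. So $\mathcal{M}(\alpha_j)\leq B-\frac12$ for all $j$, and $\alpha$ is a sum of at most $2B\,n(B-\frac12)$ roots of unity.

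In the remaining case, $N$ divides the product $N_0$ of all primes below $4B^2$. As $\mathcal{M}$ is a positive definite rational quadratic form on the lattice $\Z[\zeta_{N_0}]$, there are finitely many such $\alpha$, and they can be listed.
\end{proof}

\begin{Not}
For $x\in \T^n$ and $m\in \Z^n$ we write
\[s(x)=x_1+\dots+x_n,\qquad x^m=x_1^{m_1}\cdots x_n^{m_n}.\]
\end{Not}

\begin{Cor}\label{CorSum}
For each integer $R\geq 1$ one can compute an $n$ such that every $\alpha\in \Dims\cap [0,R]$ is of the form $s(x)$ for a torsion point $x\in \T^n$.
\end{Cor}

\begin{proof}
By Theorem \ref{TheoENO} and \eqref{EqHouse}, we can apply Proposition \ref{PropLox} with $B=R^2$. A sum with too few terms can be lengthened by means of $\zeta=\zeta\zeta_6+\zeta\zeta_6^{-1}$.
\end{proof}

\section{A compact space of Galois orbits}

The Galois orbit of a torsion point of $\T^n$ is the set of generators of a finite cyclic group. In this section we compactify the collection of these orbits by allowing groups of positive dimension. The number $n$ is fixed throughout.

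\subsection{Subgroups with cyclic component group}

For a closed subgroup $G\subseteq \T^n$, we write $G^0$ for the identity component. This is a torus, and $G$ is the direct product of $G^0$ with a finite group. In particular, each component of $G$ contains a torsion point.

\begin{Def}
We let $\Xs_n$ be the set of closed subgroups $G\subseteq \T^n$ for which $G/G^0$ is cyclic. For $G\in \Xs_n$, we denote by $G^*$ the union of those components of $G$ which generate $G/G^0$, and by $\nu_G$ the restriction of the Haar measure of $G$ to $G^*$, normalized to have mass $1$.
\end{Def}

Note that $G^*=G$ when $G$ is connected.

\begin{Def}
For a closed subgroup $G\subseteq \T^n$ and $m\in \Z^n$, let $o_G(m)\in \{1,2,\ldots,\infty\}$ be the order of the character $x\mapsto x^m$ of $G$. We say that a sequence $G_k$ \emph{converges} to $G$ if $o_{G_k}(m)\rightarrow o_G(m)$ for all $m\in \Z^n$.
\end{Def}

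\begin{Lem}\label{LemComp}
Every sequence in $\Xs_n$ has a subsequence which converges to an element of $\Xs_n$. If $G_k\rightarrow G$ in $\Xs_n$, then for all large $k$ we have $G_k\subseteq G$ and $G_k^*\subseteq G^*$, and $G_k^*$ meets every component of $G^*$.
\end{Lem}

\begin{proof}
Let $G_k\in \Xs_n$, with annihilators $\Lambda_k\subseteq \Z^n$. After passing to a subsequence, each $m\in \Z^n$ lies either in almost all $\Lambda_k$ or in only finitely many. The elements of the first kind form a subgroup $\Lambda$. Let $G\subseteq \T^n$ be its annihilator. For fixed $m$ and $j$, each of $m,2m,\ldots,jm$ eventually lies in $\Lambda_k$ if and only if it lies in $\Lambda$. Hence $G_k\rightarrow G$.

Let now $G$ be any closed subgroup with $G_k\rightarrow G$. Its annihilator is finitely generated, hence contained in $\Lambda_k$ for large $k$. So $G_k\subseteq G$, and then $G_k^0\subseteq G^0$. The finitely many non-trivial characters of $G/G^0$ remain non-trivial on $G_k$ for large $k$. This means that
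\[G_k/G_k^0\rightarrow G/G^0\]
is surjective. In particular $G\in \Xs_n$. The last two assertions hold because a surjection of finite cyclic groups maps the set of generators onto the set of generators.
\end{proof}

\begin{Lem}\label{LemEqui}
For $G\in \Xs_n$ and $m\in \Z^n$, one has
\begin{equation}\label{EqRam}
\int x^m\,d\nu_G(x)=\begin{cases} \mu(o_G(m))/\varphi(o_G(m)) & \textrm{if } o_G(m)<\infty,\\ 0 & \textrm{if } o_G(m)=\infty.\end{cases}
\end{equation}
If $G_k\rightarrow G$ in $\Xs_n$, then $G_k^*\rightarrow G^*$ for the Hausdorff distance.
\end{Lem}

\begin{proof}
A character of infinite order is non-trivial on $G^0$, so its integral over each component vanishes. A character of finite order $o$ factors through $G/G^0$, and distributes the generators of this group evenly over the primitive $o$-th roots of unity. These have sum $\mu(o)$, which proves \eqref{EqRam}.

As $\varphi(o)\rightarrow\infty$ for $o\rightarrow \infty$, it follows that $\nu_{G_k}\rightarrow \nu_G$ weakly. So any open set which meets $G^*$ also meets $G_k^*$ for large $k$. As $G^*$ is compact and eventually contains $G_k^*$, this gives convergence for the Hausdorff distance.
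\end{proof}

\subsection{House and rank}

\begin{Def}
For $G\in \Xs_n$, we put
\[K(G)=s(G^*),\qquad h(G)=\max\{|z|\mid z\in K(G)\},\]
and call $h(G)$ the \emph{house} of $G$. We call $G$ \emph{real} if $K(G)\subseteq \R$.
\end{Def}

\begin{Exa}\label{ExaFin}
Let $x\in \T^n$ be a torsion point and $\langle x\rangle$ the group it generates. Then $\langle x\rangle^*$ is the Galois orbit of $x$, so that
\[K(\langle x\rangle)=\Conj(s(x)),\qquad h(\langle x\rangle)=h(s(x)).\]
If $s(x)\in \Dims$, then by \eqref{EqHouse} the group $\langle x\rangle$ is real, with house $s(x)$.
\end{Exa}

\begin{Rem}\label{RemAlg}
Inside $\C^n=\R^{2n}$, the set $G^*$ is a finite union of sets defined by polynomial equations with real algebraic coefficients. By the Tarski--Seidenberg theorem, $h(G)$ is an algebraic number, which can be computed from generators of the annihilator of $G$.
\end{Rem}

Let us describe $K(G)$ in terms of trigonometric polynomials. Choose a torsion point $x\in G^*$. For a character $\chi$ of $G^0$, let $a_\chi$ be the sum of those $x_j$ for which the $j$-th coordinate function restricts to $\chi$ on $G^0$. The $a_\chi$ are cyclotomic integers. For $\sigma\in \Gal(\Q(x_1,\ldots,x_n)/\Q)$, put
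\begin{equation}\label{EqPol}
f_\sigma(t)=s(\sigma(x)t)=\sum_\chi \sigma(a_\chi)\chi(t),\qquad t\in G^0.
\end{equation}
The points $\sigma(x)$ are the generators of $\langle x\rangle$, and $\langle x\rangle$ surjects onto $G/G^0$. So the cosets $\sigma(x)G^0$ are precisely the components of $G^*$, and
\begin{equation}\label{EqK}
K(G)=\bigcup_\sigma f_\sigma(G^0).
\end{equation}
We also see that the characters occurring in the function $t\mapsto s(yt)$ on $G^0$ are the same for all $y\in G^*$.

\begin{Def}
The \emph{support} of $G$ is the set of characters $\chi$ of $G^0$ with $a_\chi\neq 0$. We write $L(G)$ for the group which it generates, and call the rank $r(G)$ of this free abelian group the \emph{rank} of $G$.
\end{Def}

The next proposition says in particular that the house is a continuous function for which every point is a local maximum.

\begin{Prop}\label{PropMax}
Let $G_k\rightarrow G$ in $\Xs_n$. Then the following hold.
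\begin{enumerate}[label=(\arabic*)]
\item\label{Max1} $K(G_k)\rightarrow K(G)$ for the Hausdorff distance. Hence $h(G_k)\rightarrow h(G)$, and $G$ is real if all $G_k$ are.
\item\label{Max2} For large $k$, one has $h(G_k)\leq h(G)$ and $r(G_k)\leq r(G)$.
\item\label{Max3} For large $k$, the equality $r(G_k)=r(G)$ implies $h(G_k)=h(G)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Property \ref{Max1} follows from Lemma \ref{LemEqui}. Take now $k$ so large that the conclusions of Lemma \ref{LemComp} hold. Then $K(G_k)\subseteq K(G)$, which gives the first inequality in \ref{Max2}. Considering $t\mapsto s(yt)$ for some $y\in G_k^*$, we see that each character in the support of $G_k$ is the restriction to $G_k^0$ of a character in the support of $G$. So $L(G_k)$ is contained in the image of $L(G)$ under restriction, which gives the second inequality.

If the ranks are equal, restriction to $G_k^0$ is injective on $L(G)$, as this group is torsion-free. Dually, the natural map from $G^0$ to the dual torus of $L(G)$ is already surjective on $G_k^0$. For $y\in G_k^*$ the function $t\mapsto s(yt)$ factors through this map, whence $s(yG_k^0)=s(yG^0)$. Since $G_k^*$ meets all components of $G^*$, we obtain $K(G_k)=K(G)$. This proves \ref{Max3}.
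\end{proof}

\begin{Lem}\label{LemPars}
If $G\in \Xs_n$ is real, then $2r(G)\leq h(G)^2$.
\end{Lem}

\begin{proof}
The functions $f_\sigma$ are real, so the support is closed under inversion and has at least $2r(G)$ elements. By Parseval's identity, $\sum_\chi|\sigma(a_\chi)|^2\leq h(G)^2$. Now average over $\sigma$ and use Remark \ref{RemMean}.
\end{proof}

\section{The well-ordering theorem}

We now return to the set $\Dims$. The compactness argument comes first, and is afterwards turned into an algorithm.

\subsection{The order type}

\begin{Not}
For $A\subseteq \R$, we write $A^{(0)}$ for the closure of $A$, and $A^{(j+1)}$ for the set of accumulation points of $A^{(j)}$.
\end{Not}

\begin{Prop}\label{PropDer}
The set $\Dims^{(0)}$ contains no infinite strictly decreasing sequence. If $j\geq 0$ and $\lambda\in \Dims^{(j)}$, there exist $n$ and a real $G\in \Xs_n$ with
\[h(G)=\lambda,\qquad r(G)\geq j.\]
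\end{Prop}

\begin{proof}
Fix an integer $R\geq 1$, take $n$ as in Corollary \ref{CorSum}, and put
\[\Hs_j=\{h(G)\mid G\in \Xs_n \textrm{ real},\ r(G)\geq j\}.\]
By Example \ref{ExaFin}, we have $\Dims\cap [0,R]\subseteq \Hs_0$.

Consider a sequence $h(G_k)$ in $\Hs_j$. By Lemma \ref{LemComp} we may pass to a subsequence with $G_k\rightarrow G$. By Proposition \ref{PropMax}, the numbers $h(G_k)$ then converge to $h(G)\in \Hs_j$, and are eventually at most $h(G)$. Thus $\Hs_j$ is compact and has no infinite strictly decreasing sequence. If the $h(G_k)$ are pairwise distinct, they eventually differ from $h(G)$, and Proposition \ref{PropMax} gives $r(G)\geq j+1$. So $\Hs_j^{(1)}\subseteq \Hs_{j+1}$.

By induction, $\Dims^{(j)}\cap [0,R)\subseteq \Hs_j$ for all $j$. As $R$ was arbitrary, both assertions follow.
\end{proof}

To pass from accumulation points to ordinals, we use the following standard fact.

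\begin{Lem}\label{LemOrd}
Let $A\subseteq \R$ be non-empty and bounded, with well ordered closure, and let $j\geq 1$. Then $A$ has order type at least $\omega^j$ if and only if $A^{(j)}\neq\emptyset$.
\end{Lem}

\begin{proof}
The compact set $A^{(0)}$ is order isomorphic, and hence homeomorphic, to an interval of ordinals $[0,\beta]$. The $j$-th derived set of this interval consists of the non-zero multiples of $\omega^j$ in it. So $A^{(j)}\neq\emptyset$ if and only if $\beta\geq \omega^j$. If $\beta<\omega^j$, then $A$ has order type at most $\beta+1<\omega^j$. If $\beta\geq \omega^j$, then $A$ contains the points corresponding to the successor ordinals below $\omega^j$, as these are isolated, and they form a set of order type $\omega^j$.
\end{proof}

\begin{Theorem}\label{TheoMain}
The sets $\Dims$, $\Inds$ and $\Inds_0$ are well ordered subsets of $\R$, each of order type $\omega^\omega$. Their closures consist of algebraic numbers. In particular, for every $\lambda\in \R$ there exists $\varepsilon>0$ such that the interval $(\lambda,\lambda+\varepsilon)$ contains no dimension of an object in a fusion category, and no index of a finite depth subfactor.
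\end{Theorem}

\begin{proof}
By Proposition \ref{PropDer}, the closure of $\Dims$ is well ordered. This gives the well-ordering of the three sets, and the last assertion. The closure consists of algebraic numbers by Proposition \ref{PropDer} and Remark \ref{RemAlg}.

Let $R\geq 1$ and $2j>R^2$. Proposition \ref{PropDer} and Lemma \ref{LemPars} show that $\Dims^{(j)}$ does not meet $[0,R]$. By Lemma \ref{LemOrd}, the set $\Dims\cap [0,R]$ has order type less than $\omega^j$. Hence $\Dims$ has order type at most $\omega^\omega$.

Conversely, by Example \ref{ExaBasic} the set $\Inds_0$ contains all products
\[\prod_{i=1}^j 4\cos^2(\pi/q_i),\qquad q_i\geq 3.\]
Letting the $q_i$ tend to infinity one after the other, we find that $4^j$ lies in the $j$-th derived set of the set of these products. So $\Inds_0$ has order type at least $\omega^j$ for every $j$. As $\Inds_0\subseteq \Inds\subseteq \Dims$, all three order types equal $\omega^\omega$.
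\end{proof}

\subsection{Computing a gap}

In the following, an element of $\Xs_n$ is specified by generators of its annihilator. Its components, and the numbers $o_G(m)$, can then be found from the Smith normal form.

\begin{Lem}\label{LemEff}
Let $G\in \Xs_n$, and let $b$ be rational with $0<b<h(G)$. Then one can compute finitely many groups $G_1,\ldots,G_l\in \Xs_n$, of dimension less than that of $G$, such that $h(s(x))>b$ for every torsion point $x\in G^*$ outside $G_1^*\cup\dots\cup G_l^*$.
\end{Lem}

\begin{proof}
Consider the trigonometric polynomial
\[P(x)=|s(x)|^{2N}-b^{2N}=\sum_m c_mx^m.\]
Since $|s|>b$ on a set of positive $\nu_G$-measure, the number $\eta=\int P\,d\nu_G$ is positive for large $N$. By \eqref{EqRam} it is rational and computable, so we can find such an $N$. Let $F$ be the finite set of $m$ with $c_m\neq 0$ and $o_G(m)=\infty$. Using $\varphi(o)\geq \sqrt{o/2}$, choose $B$ such that
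\[\varphi(o)>\eta^{-1}\sum_{m\in F}|c_m|\qquad \textrm{for all } o>B.\]

Let $x\in G^*$ be a torsion point. If $o_G(m)$ is finite, then $x^m$ has order $o_G(m)$, since $x$ generates $G/G^0$. Suppose that $x^m$ has order greater than $B$ for all $m\in F$. Then \eqref{EqRam} gives
\[\left|\int P\,d\nu_{\langle x\rangle}-\eta\right|<\eta.\]
So $P$ is positive at some point of $\langle x\rangle^*$, that is, $h(s(x))>b$.

Otherwise, $x$ lies in one of the groups $\{y\in G\mid (y^m)^{B!}=1\}$ with $m\in F$. These have smaller dimension than $G$, and have finitely many components. Each such component generates a group $G_i\in \Xs_n$ of its own dimension, and is contained in $G_i^*$. These $G_i$ have the required property.
\end{proof}

\begin{Theorem}\label{TheoEff}
There is an algorithm which, given a real algebraic number $\lambda\geq 1$, returns a rational number $b_0>\lambda$ with $\Dims\cap(\lambda,b_0)=\emptyset$.
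\end{Theorem}

\begin{proof}
Choose an integer $R>\lambda$, and compute $n$ as in Corollary \ref{CorSum}. We build a tree of elements of $\Xs_n$ with root $\T^n$. At a node $G$, we compare $h(G)$ with $\lambda$ by Remark \ref{RemAlg}. If $h(G)\leq \lambda$, the node is a leaf. If not, we choose a rational $b_G$ with $\lambda<b_G<h(G)$, and take as successors of $G$ the groups provided by Lemma \ref{LemEff}. The dimension drops along each edge, so the tree is finite. Let $b_0$ be the minimum of $R$ and all $b_G$.

Let $\alpha\in \Dims$ with $\lambda<\alpha\leq R$, and write $\alpha=s(x)$ for a torsion point $x$. Among the nodes $G$ with $x\in G^*$, which include the root, take one of least dimension. Then $h(G)\geq \alpha>\lambda$, so $b_G$ is defined, and $x\notin G_i^*$ for the successors $G_i$ of $G$. Hence $\alpha=h(\alpha)>b_G\geq b_0$.
\end{proof}

\begin{Rem}
We make no claim that this algorithm is practical. For small $\lambda$, explicit gaps are provided by \cite{CMS,JMS,AMP}.
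\end{Rem}

\section{The first accumulation points}

By Proposition \ref{PropDer}, accumulation points of $\Dims$ are maxima of the trigonometric polynomials \eqref{EqPol}. We estimate these maxima from below by means of their extreme coefficients. The inequalities which we need are classical, cf.~\cite{CV}.

\begin{Lem}\label{LemVis}
Let $f(z)=\sum_{j=l}^u c_jz^j$ with $l<u$, and let $H$ be the maximum of $|f|$ on $\T$.
\begin{enumerate}[label=(\arabic*)]
\item\label{Vis1} One has $H\geq |c_l|+|c_u|$.
\item\label{Vis2} If $l=-u$ and $f$ is real on $\T$, then $H\geq 2|c_u|+|c_m|$ whenever $|m|<u$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $w\in \T$, the mean of $z^{-l}f(z)$ over the solutions of $z^{u-l}=w$ is $c_l+c_uw$. A suitable choice of $w$ gives \ref{Vis1}.

For \ref{Vis2}, we may rotate the variable so that $c_u=c_{-u}\geq 0$. On the group of $2u$-th roots of unity we have $z^u=\pm1$, so the function $g(z)=H-z^uf(z)$ is non-negative there. Its mean over this group is $H-2c_u$, while the mean of $z^{-u-m}g(z)$ is $-c_m$. Hence $|c_m|\leq H-2c_u$.
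\end{proof}

\begin{Prop}\label{PropSmall}
Let $G\in \Xs_n$ be real.
\begin{enumerate}[label=(\arabic*)]
\item\label{Sm1} If $r(G)=1$, then $h(G)\in \{2,2\sqrt2\}$ or $h(G)\geq 3$.
\item\label{Sm2} If $r(G)\geq 2$, then $h(G)\geq 4$.
\end{enumerate}
\end{Prop}

\begin{proof}
We view the real functions $f_\sigma$ of \eqref{EqPol} as functions on the dual torus of $L(G)$, which is a quotient of $G^0$. By \eqref{EqK}, $h(G)$ is the largest of their supremum norms.

If $r(G)=1$, we can write
\[f_\sigma(z)=\sum_{j=-u}^u\sigma(a_j)z^j,\qquad u\geq 1,\quad a_u\neq 0.\]
Suppose that $a_m\neq 0$ for some $|m|<u$. Then $h(G)\geq 2|\sigma(a_u)|+|\sigma(a_m)|$ for all $\sigma$ by Lemma \ref{LemVis}, and averaging over $\sigma$ gives $h(G)\geq 3$ by Remark \ref{RemMean}.

If there is no such $m$, then $h(G)=2h(a_u)$. The conjugates of the algebraic integer $|a_u|^2$ are the positive numbers $|\sigma(a_u)|^2$. If $h(a_u)<2$, all conjugates of $|a_u|^2-2$ thus lie in $(-2,2)$. By Kronecker's theorem, the largest of them is $2\cos(2\pi/q)$ for some $q\geq 3$. Then $h(G)=4\cos(\pi/q)$, which equals $2$ for $q=3$, equals $2\sqrt2$ for $q=4$, and exceeds $3$ for $q\geq 5$. This proves \ref{Sm1}.

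Assume now $r(G)\geq 2$. The convex hull of the support in $L(G)\otimes \R$ is a centrally symmetric polytope of dimension $r(G)$. Choose an edge $E$ of it, and a homomorphism $\ell:L(G)\rightarrow \Z$ whose maximum $u$ on the polytope is attained exactly on $E$. As $E$ is a proper face, $u>0$. Put
\[g_\sigma(t)=\sum_{\chi\in E}\sigma(a_\chi)\chi(t).\]
For fixed $t$, all values on $\T$ of the Laurent polynomial
\[z\mapsto \sum_\chi\sigma(a_\chi)\chi(t)z^{\ell(\chi)}\]
are values of $f_\sigma$. Its coefficients in degrees $u$ and $-u$ are $g_\sigma(t)$ and $\overline{g_\sigma(t)}$. So $h(G)\geq 2|g_\sigma(t)|$ by Lemma \ref{LemVis}. Up to multiplication with a character, $g_\sigma$ is in turn a polynomial in a single non-trivial character. Its extreme coefficients are $\sigma(a_{\chi_1})$ and $\sigma(a_{\chi_2})$, where $\chi_1,\chi_2$ are the endpoints of $E$. A second application of Lemma \ref{LemVis} yields
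\[h(G)\geq 2\left(|\sigma(a_{\chi_1})|+|\sigma(a_{\chi_2})|\right).\]
The endpoints belong to the support, so averaging over $\sigma$ gives \ref{Sm2}.
\end{proof}

\begin{Theorem}\label{TheoFirst}
The three smallest accumulation points of $\Dims$ are $2$, $2\sqrt2$ and $3$. The smallest element of $\Dims^{(2)}$ is $4$, and $\Dims\cap [0,4)$ has order type $\omega^2$.
\end{Theorem}

\begin{proof}
By Propositions \ref{PropDer} and \ref{PropSmall}, we have
\[\Dims^{(1)}\subseteq \{2,2\sqrt2\}\cup[3,\infty),\qquad \Dims^{(2)}\subseteq [4,\infty).\]
On the other hand, by Example \ref{ExaBasic} the set $\Dims$ contains the strictly increasing sequences
\[2\cos(\pi/q)\rightarrow 2,\qquad 2\sqrt2\cos(\pi/q)\rightarrow 2\sqrt2,\qquad 1+2\cos(2\pi/q)\rightarrow 3.\]
It also contains all $4\cos(\pi/p)\cos(\pi/q)$ with $p,q\geq 3$, so that $4\cos(\pi/p)\in \Dims^{(1)}$ and $4\in \Dims^{(2)}$.

It follows that the accumulation points below $4$ form a sequence $\lambda_1<\lambda_2<\ldots$ tending to $4$. Put $\lambda_0=0$. By Theorem \ref{TheoMain}, no $\lambda_i$ is approached from above. So each set $\Dims\cap[\lambda_i,\lambda_{i+1})$ has $\lambda_{i+1}$ as its only accumulation point, and hence has order type $\omega$. The last assertion follows.
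\end{proof}

\begin{Rem}
The examples used above, and those in the proof of Theorem \ref{TheoMain}, are all dimensions of simple objects in unitary fusion categories. Both theorems therefore remain valid if $\Dims$ is defined using only such objects.
\end{Rem}

\section{Applications to subfactors}

So far we used only the largest point of $K(G)$. The applications in this section rely on the fact that this set contains a whole interval.

\begin{Lem}\label{LemInt}
Let $\lambda_k$ be pairwise distinct elements of $\Dims$ which converge to $\lambda$. After passing to a subsequence, there exists $\varepsilon>0$ such that each point of $[\lambda-\varepsilon,\lambda]$ is the limit of a sequence $\lambda_k'\in \Conj(\lambda_k)$.
\end{Lem}

\begin{proof}
By Corollary \ref{CorSum} and Lemma \ref{LemComp}, we may assume that $\lambda_k=s(x_k)$ for torsion points $x_k\in \T^n$ with $\langle x_k\rangle\rightarrow G$. By Proposition \ref{PropMax}, the group $G$ is real with $h(G)=\lambda$ and $r(G)\geq 1$, and the sets $\Conj(\lambda_k)$ converge to $K(G)$. In particular $\lambda\in K(G)$, so $\lambda\in f_\sigma(G^0)$ for some $\sigma$. As $f_\sigma$ is not constant and $G^0$ is connected, $f_\sigma(G^0)$ is an interval of positive length in $K(G)$, and its right endpoint is $\lambda$.
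\end{proof}

\subsection{Principal graphs with bounded branching}

\begin{Def}
The \emph{branching number} of a finite graph is the sum of the valences of its vertices of valence at least $3$. Edges are counted with multiplicity.
\end{Def}

The branching number does not change when edges are subdivided or legs are prolonged.

\begin{Theorem}
For each $b$, the finite depth subfactors whose principal graph has branching number at most $b$ have only finitely many indices greater than $4$.
\end{Theorem}

\begin{proof}
Let $\Gamma$ be such a principal graph, and $\lambda=\|\Gamma\|^2$ the index. All valences are at most $\max(b,2)$, so $\lambda\leq \max(b,2)^2$. Deleting the vertices of valence at least $3$, of which there are at most $b$, leaves a graph of norm at most $2$. By eigenvalue interlacing, $\Gamma$ has at most $2b$ eigenvalues outside $[-2,2]$. The conjugates of $\lambda$ are squares of eigenvalues of $\Gamma$, so at most $2b$ of them exceed $4$.

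If there were infinitely many such indices above $4$, Theorem \ref{TheoMain} would provide a strictly increasing sequence $\lambda_k$ of them. Its limit is finite and greater than $4$. By Lemma \ref{LemInt}, the number of conjugates of $\lambda_k$ which exceed $4$ is then unbounded, a contradiction.
\end{proof}

\subsection{Limits of finite depth planar algebras}

By a planar algebra we mean a spherical subfactor planar algebra \cite{Jon2}. The projections in the even box spaces of a planar algebra $P$ form a rigid C$^*$-tensor category $\CatC$. It is generated by a self-conjugate object $Z$, whose dimension $d(Z)$ is the index of $P$. It is a fusion category precisely when $P$ has finite depth, and then $d=\FP$.

\begin{Def}
A sequence of planar algebras $P^{(k)}$ \emph{converges} to $P$ if each box space of $P$ can, for large $k$, be identified linearly with the corresponding box space of $P^{(k)}$, in such a way that the involutions and the multilinear maps of every planar tangle converge to those of $P$.
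\end{Def}

Let $\CatC_k$ be the category of $P^{(k)}$. By functional calculus, each projection of $P$ is a limit of projections of $P^{(k)}$. The dimensions of the morphism spaces between such projections are ranks of converging idempotent maps, and so are eventually those in $P$. Hence each $Y\in \Irr(\CatC)$ determines for large $k$ an object $Y_k\in \Irr(\CatC_k)$, each fusion rule of $\CatC$ eventually holds in $\CatC_k$, and $d(Y_k)\rightarrow d(Y)$.

We recall the following from \cite[Sections 3--5]{PV}. A function $\psi:\Irr(\CatC)\rightarrow \C$ is a \emph{cp-multiplier} if, for all objects $U$ and $V$, the linear map on
\[\End(U\otimes V)\cong \Mor(\bar{U}\otimes U,V\otimes \bar{V})\]
which multiplies the $Y$-isotypic part by $\psi(Y)$ is completely positive. For a finitely supported vector $v$ in the regular representation $\ell^2(\Irr(\CatC))$ of the fusion algebra, the function $Y\mapsto \langle Yv,v\rangle/d(Y)$ is a cp-multiplier. Finally, $P$ has \emph{property (T)} if every sequence of cp-multipliers which converges pointwise to $1$ converges uniformly.

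\begin{Theorem}\label{TheoLim}
Let $P^{(k)}$ be planar algebras of finite depth and index $\lambda_k$, converging to a planar algebra $P$ of index $\lambda$. Then the following hold.
\begin{enumerate}[label=(\arabic*)]
\item\label{Lim1} The number $\lambda$ is algebraic, and $\lambda_k\leq \lambda$ for large $k$.
\item\label{Lim2} If $P$ has property (T), then $\lambda_k=\lambda$ for large $k$. In particular, $\lambda$ is a cyclotomic integer.
\end{enumerate}
\end{Theorem}

\begin{proof}
As $\lambda_k\in \Dims$ and $\lambda_k\rightarrow \lambda$, assertion \ref{Lim1} follows from Theorem \ref{TheoMain}.

Suppose that $\lambda_k\neq \lambda$ for infinitely many $k$. Passing to a subsequence, we may assume that the conclusion of Lemma \ref{LemInt} holds, with $\varepsilon<\lambda$. Fix $t\in [\lambda-\varepsilon,\lambda)$, and choose automorphisms $\sigma_k$ of $\overline{\Q}$ with $\sigma_k(\lambda_k)\rightarrow t$. Then $\sigma_k\circ d$ is a character of the fusion ring of $\CatC_k$, and its absolute value on any object is at most the dimension, by \eqref{EqHouse}. The complex fusion algebra of $\CatC_k$ is a finite-dimensional C$^*$-algebra, so this character occurs in the regular representation. Hence $(\sigma_k\circ d)/d$ is a cp-multiplier of $\CatC_k$.

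Along a further subsequence, the limits $\chi_t(Y)=\lim_k\sigma_k(d(Y_k))$ exist for all $Y\in \Irr(\CatC)$. They define a character $\chi_t$ of the fusion ring of $\CatC$ with $\chi_t(Z)=t$. The function $\psi_t=\chi_t/d$ is bounded by $1$. It is a cp-multiplier, because the maps in the definition are built from tangles and isotypic projections, and complete positivity passes to the limit.

For each $m\geq 1$ we have
\begin{equation}\label{EqConv}
(t/\lambda)^m=\sum_{Y\in \Irr(\CatC)}\frac{d(Y)\dim\Mor(Y,Z^{\otimes m})}{\lambda^m}\,\psi_t(Y).
\end{equation}
The right hand side is a finite convex combination, with weights independent of $t$. Fixing $m$ and letting $t\rightarrow \lambda$, we find $\psi_t(Y)\rightarrow 1$ for each $Y$ contained in $Z^{\otimes m}$. So $\psi_t\rightarrow 1$ pointwise. Fixing $t$ and letting $m\rightarrow\infty$ in \eqref{EqConv}, we find $\inf_Y \operatorname{Re}\psi_t(Y)\leq 0$. So the convergence is not uniform along any sequence $t\rightarrow \lambda$, and $P$ does not have property (T). This proves \ref{Lim2}.
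\end{proof}

\begin{Exa}
\begin{enumerate}[label=(\arabic*)]
\item The planar algebras with principal graph $A_k$ converge to the Temperley--Lieb planar algebra of index $4$. So the inequality in Theorem \ref{TheoLim} can be strict.
\item For $0<q<1$, the planar algebra of the fundamental representation of $SU_q(3)$ has property (T) by \cite[Section 8]{PV}, which builds on \cite{Ara}. It is therefore not a limit of finite depth planar algebras if its index $(q^{-2}+1+q^2)^2$ is not a cyclotomic integer.
\end{enumerate}
\end{Exa}

\begin{thebibliography}{99}

\bibitem{AMP} N.~Afzaly, S.~Morrison and D.~Penneys, The classification of subfactors with index at most $5\frac14$, \emph{Mem. Amer. Math. Soc.} \textbf{284} (2023).

\bibitem{AIM} American Institute of Mathematics, Problem list of the workshop \emph{Classifying fusion categories} (2012).

\bibitem{Ara} Y.~Arano, Unitary spherical representations of Drinfeld doubles, \emph{J. Reine Angew. Math.} \textbf{742} (2018).

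\bibitem{AY} M.~Asaeda and S.~Yasuda, On Haagerup's list of potential principal graphs of subfactors, \emph{Comm. Math. Phys.} \textbf{286} (2009).

\bibitem{Bil} Yu.~Bilu, Limit distribution of small points on algebraic tori, \emph{Duke Math. J.} \textbf{89} (1997).

\bibitem{CG} F.~Calegari and Z.~Guo, Abelian spiders and real cyclotomic integers, \emph{Trans. Amer. Math. Soc.} \textbf{370} (2018).

\bibitem{CMS} F.~Calegari, S.~Morrison and N.~Snyder, Cyclotomic integers, fusion categories, and subfactors, with an appendix by V.~Ostrik, \emph{Comm. Math. Phys.} \textbf{303} (2011).

\bibitem{Cas} J.W.S.~Cassels, On a conjecture of R.M. Robinson about sums of roots of unity, \emph{J. Reine Angew. Math.} \textbf{238} (1969).

\bibitem{CV} J.G.~van der Corput and C.~Visser, Inequalities concerning polynomials and trigonometric polynomials, \emph{Indag. Math.} \textbf{8} (1946).

\bibitem{DZ} R.~Dvornicich and U.~Zannier, Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps), \emph{Duke Math. J.} \textbf{139} (2007).

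\bibitem{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik, On fusion categories, \emph{Ann. of Math.} \textbf{162} (2005).

\bibitem{Haa} U.~Haagerup, Principal graphs of subfactors in the index range $4<[M:N]<3+\sqrt2$, in: \emph{Subfactors (Kyuzeso, 1993)}, World Scientific (1994).

\bibitem{Jon1} V.F.R.~Jones, Index for subfactors, \emph{Invent. Math.} \textbf{72} (1983).

\bibitem{Jon2} V.F.R.~Jones, Planar algebras, I, arXiv:math/9909027.

\bibitem{JMS} V.F.R.~Jones, S.~Morrison and N.~Snyder, The classification of subfactors of index at most $5$, \emph{Bull. Amer. Math. Soc.} \textbf{51} (2014).

\bibitem{Lox} J.H.~Loxton, On the maximum modulus of cyclotomic integers, \emph{Acta Arith.} \textbf{22} (1972).

\bibitem{MOS} J.~McKee, B.-K.~Oh and C.~Smyth, The Cassels heights of cyclotomic integers, \emph{Math. Z.} \textbf{302} (2022).

\bibitem{PV} S.~Popa and S.~Vaes, Representation theory for subfactors, $\lambda$-lattices and C$^*$-tensor categories, \emph{Comm. Math. Phys.} \textbf{340} (2015).

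\bibitem{She} J.B.~Shearer, On the distribution of the maximum eigenvalue of graphs, \emph{Linear Algebra Appl.} \textbf{114/115} (1989).

\bibitem{Thu} W.P.~Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University (1979).

\bibitem{WW} J.~Wan and J.~Wu, A half-line of indices of irreducible subfactors of the hyperfinite II$_1$ factor, arXiv:2612.20589.

\end{thebibliography}

\end{document}
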